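\documentclass[a4paper,12pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,mathrsfs,enumerate,cite}

\newtheorem{df}{Definition}[section]
\newtheorem{prop}[df]{Proposition}
\newtheorem{thm}[df]{Theorem}
\newtheorem{lem}[df]{Lemma}
\newtheorem{dfn}{Definition}
\newtheorem{thrm}[dfn]{Theorem}
\newtheorem{conj}[dfn]{Conjecture}

\newcommand{\prf}{\noindent\textit{Proof}}
\newcommand{\cqfd}{\hfill$\square$\medskip}
\newcommand{\head}[1]{\medskip\noindent\textit{#1. ---}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\XD}{X\backslash D}
\newcommand{\eps}{\varepsilon}
\newcommand{\scal}{\mathbf{s}}
\newcommand{\sbar}{\overline{\scal}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\DF}{\operatorname{DF}}
\newcommand{\Aut}{\operatorname{Aut}_{\rm red}(X,D)}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
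\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\lich}{\mathbb{L}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\sX}{\mathscr{X}}
\newcommand{\sL}{\mathscr{L}}

\title{\large NOTE ON EXTREMAL K\"AHLER METRICS OF POINCAR\'E TYPE AND K-STABILITY}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $D$ be a simple normal crossing divisor in a compact K\"ahler manifold $X$.
Auvray's Futaki character uses holomorphic vector fields to obstruct canonical metrics with cusps along $D$.
We extend the obstruction to test configurations:
if a polarised class contains an extremal metric of Poincar\'e type,
then the pair $(X,D)$ is relatively K-polystable, and uniformly so when $D$ is smooth.
In any K\"ahler class, we show that such a metric is unique up to automorphisms of the pair
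and, for $D$ smooth, that its existence makes the K-energy coercive.
Nothing is assumed about the holomorphic vector fields of $X$ or $D$.
\end{abstract}

\begin{center}\rule{3cm}{0.25pt}\end{center}

\section*{Introduction}

On a compact K\"ahler manifold, the necessary conditions for a canonical metric come in three levels of increasing strength.
The first involves holomorphic vector fields only, through the Futaki character.
The second, K-polystability, prescribes the sign of a generalised Futaki invariant on every test configuration.
The third bounds this invariant below by a norm, and reflects the coercivity of the K-energy.
Berman, Darvas and Lu \cite{bdl2} reached the analytic form of the third level for constant scalar curvature metrics,
building on \cite{bb,dr}.

This note deals with the same three levels for complete metrics on the complement of a simple normal crossing divisor
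$D=\sum_{j=1}^N D_j$ in a compact K\"ahler manifold $(X,J,\omega_X)$ of dimension $m$.
The metrics are those of \cite{auv1,auv4}:

\begin{dfn}
A K\"ahler metric $\omega$ on $\XD$ is \textbf{of Poincar\'e type} if, in coordinates where $D=\{z^1\cdots z^k=0\}$,
it is uniformly equivalent to
\[
\sum_{j\le k}\frac{i\,dz^j\wedge d\overline{z^j}}{|z^j|^2\log^2(|z^j|^2)}+\sum_{j>k}i\,dz^j\wedge d\overline{z^j}
\]
and all its derivatives are bounded for this model.
It has \textbf{class $[\omega_X]$} if $\omega=\omega_X+dd^c\varphi$, where $d\varphi$ is bounded at all orders and
$\varphi=\mathcal{O}\big(1+\sum_{j\le k}\log(-\log|z^j|^2)\big)$.
It is \textbf{extremal} if the gradient $\sK$ of its scalar curvature is holomorphic.
\end{dfn}

The first level is the subject of Auvray's note \cite{auv4}.
There, the Futaki character of a Poincar\'e class is shown to differ from the smooth one by an integral over $D$.
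This is used to express a strict inequality, one for each $D_j$, that holds whenever an extremal metric exists
(see also \cite{auv2,auv3}).
The second level was predicted in \cite[\S3.1]{sze}:

\begin{conj}[Sz\'ekelyhidi]\label{conj}
Let $L$ be ample and $D$ smooth.
An extremal metric of Poincar\'e type exists in the class of $L$ if and only if
$(X,D,L)$ is relatively K-polystable and satisfies a numerical constraint attached to the deformation to the normal cone of $D$.
\end{conj}

The constraint has been identified with Auvray's inequality in the constant scalar curvature case and in the toric case,
and the ``if'' direction needs further hypotheses; see \cite{aas} for both points.
The necessity of the stability condition was known in special situations only.
Toric degenerations of toric pairs are treated in \cite{aas}.
Aoi \cite{aoi} obtains K-\emph{semi}stability when the scalar curvature is constant, $D\in|L|$ is smooth,
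and neither $D$ nor the pair has holomorphic vector fields.

\head{Results}
Let $\Aut$ be the connected group generated by the holomorphic vector fields on $X$
that are tangent to $D$ and have a zero.
Given an extremal metric $\omega$ of Poincar\'e type, call a compact torus $T\subset\Aut$ \emph{adapted}
if it preserves $\omega$ and $J\sK\in\operatorname{Lie}(T)$.
We shall see that some maximal torus of $\Aut$ is adapted.
When the scalar curvature is constant, the trivial torus is adapted too.

Write $\DF^D_{\sK}$ for the Donaldson--Futaki invariant of the pair with cone angle zero, taken relatively to $\sK$,
and $J^{\rm NA}_T$ for the reduced $J$-norm; both are recalled in Section \ref{subsec_tc}.

\begin{thrm}\label{thm_main1}
Let $L$ be ample. Assume that $\XD$ carries an extremal metric of Poincar\'e type of class $4\pi c_1(L)$,
and let $T$ be an adapted torus.
Then every normal ample $T$-equivariant test configuration satisfies
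\[
\DF^D_{\sK}(\sX,\sL)\ge0,
\]
with equality if and only if it is a product configuration of the pair.
If $D$ is smooth and $T$ is maximal, there is $\delta>0$ such that all these configurations satisfy
\[
\DF^D_{\sK}(\sX,\sL)\ge\delta\,J^{\rm NA}_T(\sX,\sL).
\]
\end{thrm}

The Futaki character of \cite{auv4} corresponds to product configurations,
and the numerical constraint to one family of configurations for each $D_j$.
Theorem \ref{thm_main1} gives an inequality for every configuration.
In particular, the stability condition of Conjecture \ref{conj} is necessary, even when $D$ has crossings.

The theorem follows from an analytic one, valid in every K\"ahler class.
Let $\cE^p$ be the space of $T$-invariant potentials of finite $p$-energy, $E$ the Monge--Amp\`ere energy,
and $M$ the K-energy of the pair relative to $\sK$ (Part \ref{sctn_energy}).
We write $g^\sharp u$ for the action of an automorphism $g$ on a potential $u$.

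\begin{thrm}\label{thm_main2}
Let $\omega=\omega_X+dd^c\varphi$ be extremal of Poincar\'e type, and let $T$ be an adapted torus.
\begin{enumerate}[(i)]
\item The potential $\varphi$ minimises $M$ on $\cE^1$.
Every minimiser lying in $\cE^2$ is a potential of $g^*\omega$ for some $g\in\Aut$.
\item Every extremal metric of Poincar\'e type of class $[\omega_X]$ equals $g^*\omega$ for some $g\in\Aut$.
\item If $D$ is smooth and $T$ is maximal, there are $\delta,C>0$ such that
\[
M(u)\ge\delta\inf_{g\in T^{\C}}d_1(\varphi,g^\sharp u)-C
\qquad\text{for all } u\in\cE^1\text{ with }E(u)=E(\varphi).
\]
\end{enumerate}
\end{thrm}

Uniqueness was proved by Auvray \cite{auv1} for constant scalar curvature and $K_X+D$ ample.
Xu--Zheng \cite{xz} and Xu \cite{xu} proved it for smooth $D$, under restrictions tied to the automorphisms of $D$.
Xiao \cite{xiao} established the convexity of $M$ on $\cE^1$, and conjectured a list of conditions equivalent to existence.
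Assertion (iii) is the necessity of the first of them, global coercivity.
It is also the hypothesis under which \cite{xiao} derives coercivity for all small cone angles.

The proofs of uniqueness in \cite{bb,bdl2} deform the metric to a solution of a twisted equation.
With cusps, this calls for a linear theory that is delicate when $D$ has vector fields or crossings.
We proceed differently.
We apply the slope inequality of Chen \cite{chen2} and Berman--Berndtsson \cite{bb} at the neighbouring potentials $\varphi+\eps f$,
and let $\eps$ go to $0$.
This shows that the initial velocity of the geodesic from $\varphi$ to another minimiser is killed by the Lichnerowicz operator.
For assertions (i) and (ii), no asymptotic expansion of $\omega$ is needed.
For (iii), velocities are only integrable, and we control them at infinity with the asymptotics of \cite{auv3}.
These are available for smooth $D$ only, and we do not prove the uniform statements when $D$ has crossings.

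\head{Organisation of the article}
Part \ref{sctn_energy} introduces the K-energy of a Poincar\'e class and proves the slope inequality.
Part \ref{sctn_min} proves assertions (i) and (ii) of Theorem \ref{thm_main2};
its last section contains the key estimate, Lemma \ref{lem_key}.
In Part \ref{sctn_app} we prove assertion (iii), and then Theorem \ref{thm_main1}.

\medskip
\textbf{\textit{Throughout, $X$ is connected and $dd^c=2i\partial\overline\partial$.
We set $\Ric(\omega)=-dd^c\log\omega^m$, so that its trace $\scal(\omega)$ is the Riemannian scalar curvature.}}

\section{The K-energy of a Poincar\'e class}\label{sctn_energy}

In this part, $T\subset\Aut$ is any compact torus.
The form $\omega_X$ and all potentials are $T$-invariant.

\subsection{Potentials of finite energy}

\head{Reminder: the compact case}
Let $\cH$ be the space of smooth K\"ahler potentials on $X$.
Put $\omega_u=\omega_X+dd^cu$, $V=\int_X\omega_X^m$ and $\mu_u=\omega_u^m/V$.
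For $p=1,2$, let $\cE^p$ consist of the $\omega_X$-psh functions $u$ such that
the non-pluripolar measure $\mu_u$ has mass $1$ and $u\in L^p(\mu_u)$.
For a smooth closed $(1,1)$-form $\theta$, set
\begin{gather*}
E(u)=\frac1{(m+1)V}\sum_{k=0}^m\int u\,\omega_u^k\wedge\omega_X^{m-k},\qquad
E^\theta(u)=\frac1V\sum_{k=0}^{m-1}\int u\,\theta\wedge\omega_u^k\wedge\omega_X^{m-1-k},\\
I(u,u')=\int(u-u')(\mu_{u'}-\mu_u).
\end{gather*}
The usual K-energy is $\mathcal K(u)=\Ent(\mu_u|\mu_0)-E^{\Ric(\omega_X)}(u)+\sbar_XE(u)$,
where $\Ent$ is the relative entropy and $\sbar_X$ is the mean of $\scal(\omega_X)$.

Fix a field $\sK$ with $J\sK\in\operatorname{Lie}(T)$, and a function $\ell_0$ whose $\omega_X$-gradient is $\sK$.
For $u\in\cH$, the function $\ell_u=\ell_0+\sK\cdot u$ has $\omega_u$-gradient $\sK$ and the same range as $\ell_0$.
Let $E_\ell$ be the primitive on $\cH$, vanishing at $0$, of the $1$-form $f\mapsto\int f\ell_u\,\mu_u$.
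The choice $\ell_0=1$ gives back $E$.

We use the following results.
Facts (F1)--(F3) are in \cite{gz,bbgz,bbegz,dar1,dar2,bdl1}, and (F4) is in \cite{chen1,dar1,bb,bwn}.

\begin{enumerate}[(F1)]
\item The space $\cE^p$ is the completion of $\cH$ for a distance $d_p$, and $d_1\le d_2$.
Every $u\in\cE^p$ is a decreasing limit of elements of $\cH$, and any such sequence converges for $d_p$.
If $P(u,u')\in\cE^1$ is the largest $\omega_X$-psh function below $u$ and $u'$, then
\[
d_1(u,u')=E(u)+E(u')-2E(P(u,u')).
\]
This quantity is comparable to $\int|u-u'|(\mu_u+\mu_{u'})$.
A subset of $\cE^1$ is bounded if and only if $\sup u$ and $-E(u)$ are bounded above on it.
Convergence for $d_1$ implies convergence in $L^1(\mu_w)$ for every $w\in\cE^1$.

\item The set $\cE^1$ is convex, $E$ is concave, and
\[
0\le I(u,u')\le(m+1)\Big(\int(u-u')\mu_{u'}-E(u)+E(u')\Big).
\]
The functional $I$ satisfies the triangle inequality up to a multiplicative constant.
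If $I(u_k,u)\to0$ and $\sup u_k=\sup u$, then $d_1(u_k,u)\to0$.
The map $u\mapsto\mu_u$ is weakly continuous on $\cE^1$.
The maps $E^\theta$ and $(u,u')\mapsto\int u'\mu_u$ are continuous, and bounded on bounded sets.

\item A \emph{subgeodesic} is a family $(w_t)$ such that $(x,\tau)\mapsto w_{\operatorname{Re}\tau}(x)$ is $\omega_X$-psh.
The \emph{geodesic} $(u_t)_{0\le t\le1}$ between $u_0,u_1\in\cE^p$ is the largest subgeodesic
whose upper limits at the ends are at most $u_0$ and $u_1$.
It is convex in $t$, it is a constant speed $d_p$-geodesic, and $E$ is affine along it.
Its subsegments are geodesics.
It depends monotonically and $d_1$-continuously on its ends.
The space $(\cE^2,d_2)$ is CAT(0).

\item If $u_0,u_1\in\cH$, then $d_p(u_0,u_1)^p=\int|\dot u_0|^p\mu_{u_0}$.
Moreover $\mathcal K(u_t)$ is convex on $[0,1]$, and $E_\ell(u_t)$ is affine with slope $\int\dot u_0\ell_{u_0}\mu_{u_0}$.
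The functional $E_\ell$ is $d_1$-Lipschitz, and its extension to $\cE^1$ is affine along geodesics.
\end{enumerate}

\head{Potentials of Poincar\'e type}
Let $\sigma_j$ be a section defining $D_j$.
Choose hermitian metrics such that the functions $|\sigma_j|^2$ are $T$-invariant and at most $e^{-e}$.
When $D$ is smooth, choose $|\sigma_j|$ constant near the other components. Put
\[
|\sigma|^2=\prod_j|\sigma_j|^2,\qquad\rho=\sum_j\log(-\log|\sigma_j|^2)\ge1 .
\]
Let $\cC$ be the space of smooth $T$-invariant functions $f=\mathcal O(\rho)$ on $\XD$
such that $df$ is bounded at all orders for Poincar\'e type metrics. It contains $\rho$.
Let $\cP$ be the set of $\psi\in\cC$ such that $\omega_\psi$ is of Poincar\'e type.

Recall from \cite{auv1,auv4} that these metrics are complete, with bounded curvature and $\int_{\XD}\omega_\psi^m=V$.
The distance to a base point is $\mathcal O(\rho)$, and all powers of $\rho$ are integrable.
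Hence integrations by parts involving elements of $\cC$ produce no boundary term.
Each $\psi\in\cP$ tends to $-\infty$ along $D$, and thus defines an element of $\cE^2$.
The set $\cP$ is dense in $\cE^1$, since it contains $(1-\eps)u+\eps\psi$ for $u\in\cH$ and $0<\eps\le1$.

We borrow a regularisation from \cite[\S1.1]{auv4}.
Let $\kappa$ be a smooth convex function with $\kappa(x)=0$ for $x\le-1$ and $\kappa(x)=x$ for $x\ge1$. Then
\begin{equation}\label{eq_reg}
\psi^{(k)}:=\kappa(\psi+k)-k\in\cH
\end{equation}
decreases to $\psi$, and equals $\psi$ on $U_k:=\{\psi>1-k\}$. The sets $U_k$ exhaust $\XD$.

\subsection{Initial velocities}

Let $\psi\in\cP$ and $u\in\cE^1$, and let $(u_t)$ be the geodesic from $\psi$ to $u$. On $\XD$, define
\[
v_\psi(u)=\inf_{0<t\le1}\frac{u_t-\psi}{t}=\lim_{t\searrow0}\frac{u_t-\psi}{t}.
\]
This function is $T$-invariant, at most $u-\psi$, and nondecreasing in $u$. Also $v_\psi(u_t)=t\,v_\psi(u)$.

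\begin{lem}\label{lem_vel}
The function $v=v_\psi(u)$ satisfies
\begin{equation}\label{eq_vel}
\int|v|\,\mu_\psi=d_1(\psi,u),\quad
\int v\,\mu_\psi=E(u)-E(\psi),\quad
\int v\,\ell_\psi\,\mu_\psi=E_\ell(u)-E_\ell(\psi).
\end{equation}
If $u\in\cE^2$, then $\|v\|_{L^2(\mu_\psi)}\le d_2(\psi,u)$. Finally, for $u,u'\in\cE^1$,
\begin{equation}\label{eq_contr}
\|v_\psi(u)-v_\psi(u')\|_{L^1(\mu_\psi)}\le d_1(u,u').
\end{equation}
\end{lem}

\prf. ---
Assume first that $u\in\cH$, and let $v_k$ be the initial velocity of the geodesic from $\psi^{(k)}$ to $u$.
These geodesics decrease to $(u_t)$.
Exchanging two infima, we see that $(v_k)_{k\ge j}$ decreases to $v$ on $U_j$.
By (F4), $\int v_k^2\,\mu_{\psi^{(k)}}\to d_2(\psi,u)^2$, which gives the $L^2$ bound.
For $k\ge j$, the measures $\mu_{\psi^{(k)}}$ and $\mu_\psi$ agree on $U_j$ and have the same total mass, so
\[
\int_{X\backslash U_j}|v_k|\,\mu_{\psi^{(k)}}\le C\mu_\psi(X\backslash U_j)^{1/2}.
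\]
The functions $\ell_{\psi^{(k)}}$ are uniformly bounded.
We may therefore let $k$, then $j$, go to infinity in the identities of (F4). This gives \eqref{eq_vel}.

For general $u$, take a sequence in $\cH$ decreasing to $u$.
The corresponding velocities at $\psi$ decrease to $v$, and monotone convergence applies.

For \eqref{eq_contr}, let $P=P(u,u')$. By monotonicity,
\[
|v_\psi(u)-v_\psi(u')|\le v_\psi(u)+v_\psi(u')-2v_\psi(P).
\]
Integrate this, and use \eqref{eq_vel} and (F1).
\cqfd

In particular, $(u_t-\psi)/t$ tends to $v_\psi(u)$ in $L^1(\mu_\psi)$.

\subsection{The K-energy and its slope}

\head{Definition}
The form $\theta=\Ric(\omega_X)+dd^c\log|\sigma|^2$ on $\XD$ extends smoothly to $X$.
The measure $\nu=e^{-2\rho}|\sigma|^{-2}\mu_0$ is finite, and comparable to $\mu_\psi$ for each $\psi\in\cP$.
For $u\in\cE^1$, set
\[
M(u)=\Ent(\mu_u|\nu)-2\int\rho\,\mu_u-E^\theta(u)+E_\ell(u)\ \in(-\infty,+\infty].
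\]
Any $f\in\cC$ is a multiple of a difference of two elements of $\cP$.
By (F2), the map $u\mapsto\int f\mu_u$ is therefore finite and continuous on $\cE^1$.
Hence all terms of $M$ but the entropy are continuous, and $M$ is lower semicontinuous. It is finite on $\cP$.

For bounded $u$, the Lelong--Poincar\'e formula gives, up to a constant independent of $u$,
\begin{equation}\label{eq_link}
M(u)=\mathcal K(u)-\sbar_XE(u)+E_\ell(u)
+\frac{4\pi}V\sum_{j=1}^N\sum_{k=0}^{m-1}\int_{D_j}u\,\omega_u^k\wedge\omega_X^{m-1-k}.
\end{equation}
The last term is a positive combination of the Monge--Amp\`ere energies of the $u|_{D_j}$.
Up to sign and normalisation, it integrates the divisor term in the formula of \cite{auv4} for the Futaki character.

The next statement is a special case of a result of Xiao \cite{xiao}.
We include a proof, modelled on \cite{bdl1}.

\begin{prop}\label{prop_conv}
Every $u\in\cE^1$ is the $d_1$-limit of a sequence $u_k\in\cH$ with $M(u_k)\to M(u)$.
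The functional $M$ is convex along geodesics.
\end{prop}

\prf. ---
It is enough to approximate $u$ with convergence of the entropy.
We may assume that $\sup u=0$ and, by semicontinuity, that $\mu_u=h\nu$ has finite entropy.

Let $A_k=\{h\le k,\ \rho\le k\}$ and $c_k=\mu_u(A_k)^{-1}$, so that $c_k\to1$.
By \cite{gz}, a probability measure dominated by a multiple of $\mu_u$ is the Monge--Amp\`ere measure of
a unique finite energy potential of supremum $0$.
Let $u_k$ correspond to $c_k\mathbf 1_{A_k}\mu_u$; it is $T$-invariant by uniqueness. Then
\[
I(u_k,u)\le(c_k-1)\int|u_k|\,\mu_{u_k}+\int_{X\backslash A_k}|u|\,\mu_u .
\]
By (F2), $\int|u_k|\mu_{u_k}\le I(u_k,0)+C\le C'(1+I(u_k,u))$. Hence $I(u_k,u)\to0$.
The entropies converge by dominated convergence.

We are reduced to the case $\mu_u=h\mu_0$ with $h$ bounded.
Approximate $h$ almost everywhere by uniformly bounded, smooth, positive, invariant probability densities $h_k$.
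Yau's theorem gives $u_k\in\cH$ with $\mu_{u_k}=h_k\mu_0$ and $\sup u_k=0$, and these are uniformly bounded.
By dominated convergence, $I(u_k,u)\to0$ and
\[
\Ent(\mu_{u_k}|\nu)=\int h_k\big(\log h_k+2\rho+\log|\sigma|^2\big)\mu_0\longrightarrow\Ent(\mu_u|\nu).
\]

For a geodesic with ends in $\cH$, convexity follows from \eqref{eq_link} and (F4).
Indeed $(u_t|_{D_j})$ is a bounded subgeodesic, so its energy is convex.
The general case follows by approximating the ends as above, and using (F3) and semicontinuity.
\cqfd

\head{The slope inequality}
For $\psi\in\cP$, we consider the bounded function
\[
S(\psi)=\scal(\omega_\psi)-\ell_\psi .
\]

\begin{prop}\label{prop_slope}
For all $\psi\in\cP$ and $u\in\cE^1$,
\[
M(u)-M(\psi)\ge-\int S(\psi)\,v_\psi(u)\,\mu_\psi .
\]
\end{prop}

\prf. ---
The function $F=\log(|\sigma|^2\omega_\psi^m/\omega_X^m)$ lies in $\cC$, and $dd^cF=\theta-\Ric(\omega_\psi)$ on $\XD$.
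The functional $\Lambda(u)=\int F\mu_u-E^\theta(u)$ is continuous on $\cE^1$, and
\begin{equation}\label{eq_split}
M(u)=\Ent(\mu_u|\mu_\psi)+\Lambda(u)+E_\ell(u).
\end{equation}
We claim that, for a constant $C$ depending only on $\psi$,
\begin{equation}\label{eq_Lambda}
\Lambda(u)-\Lambda(\psi)\ge-\int(u-\psi)\,\scal(\omega_\psi)\,\mu_\psi-C\,I(u,\psi).
\end{equation}
Both sides are continuous in $u$, so we may take $u\in\cP$.
Put $w=u-\psi$, $\varpi_r=\omega_{\psi+rw}$ and $\lambda(r)=\Lambda(\psi+rw)$. Integration by parts gives
\begin{align*}
\lambda'(r)&=-\frac mV\int w\,\Ric(\omega_\psi)\wedge\varpi_r^{m-1},\\
\lambda''(r)&=\frac{m(m-1)}V\int dw\wedge d^cw\wedge\Ric(\omega_\psi)\wedge\varpi_r^{m-2}.
\end{align*}
Since $\Ric(\omega_\psi)$ is bounded and $(1-r)\omega_\psi\le\varpi_r$,
\[
\int_0^1(1-r)\lambda''(r)\,dr\ge-C\int_0^1\frac mV\int dw\wedge d^cw\wedge\varpi_r^{m-1}\,dr=-C\,I(u,\psi).
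\]
Taylor's formula yields \eqref{eq_Lambda}.

Now let $(u_t)$ be the geodesic from $\psi$ to $u$, and $v=v_\psi(u)$. By (F2) and Lemma \ref{lem_vel},
\[
I(u_t,\psi)\le(m+1)\int(u_t-\psi-tv)\,\mu_\psi=o(t).
\]
The entropy in \eqref{eq_split} is nonnegative and vanishes at $\psi$.
So \eqref{eq_Lambda} and \eqref{eq_vel}, applied to $u_t$, give
\[
M(u_t)-M(\psi)\ge-t\int S(\psi)\,v\,\mu_\psi-o(t).
\]
By convexity, the left-hand side is at most $t(M(u)-M(\psi))$.
\cqfd

\section{Minimisers of the K-energy}\label{sctn_min}

\subsection{Statement}\label{subsec_stat}

\head{Symmetries}
We use two facts from \cite[\S1.1]{auv4}, valid for any metric of Poincar\'e type of class $[\omega_X]$.
First, an $L^2$ holomorphic vector field on $\XD$ extends to $X$, is tangent to $D$, and is bounded at all orders.
Second, its dual $1$-form can be written $\xi+df+d^ch$,
where $\xi$ is a harmonic form on $X$ and $f,h$ are bounded at all orders.
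As in the compact case, the field lies in the Lie algebra of $\Aut$ exactly when $\xi=0$.

\begin{lem}\label{lem_sym}
Let $\omega$ be of Poincar\'e type and of class $[\omega_X]$.
\begin{enumerate}[(i)]
\item If the gradient of a real function $p$ is holomorphic and $L^2$,
then $p$ is bounded at all orders and $\nabla p\in\operatorname{Lie}\Aut$.
\item A connected abelian subgroup of $\Aut$ preserving $\omega$ lies in a compact torus of $\Aut$ preserving $\omega$.
\end{enumerate}
\end{lem}

\prf. ---
(i) Write $dp=\xi+df+d^ch$.
Applying $d$ and $d^c$ shows that $h$ and $p-f$ are pluriharmonic on $\XD$.
They are $\mathcal O(\rho)$, so they extend to $X$ and are constant. Hence $\xi=0$.

(ii) As $\omega$ is complete with finite volume, isometries keep a base point in a bounded set.
The holomorphic isometries of $\XD$ thus form a compact Lie group, in which the closure of our subgroup is a torus.
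Killing fields are Jacobi fields along geodesics and the curvature is bounded, so their norms are $\mathcal O(e^{C\rho})$.
This growth is polynomial in the $\log|\sigma_j|$.
Holomorphic Killing fields therefore extend to $X$, tangentially to $D$, and the torus acts on $X$.
It lies in $\Aut$, which is closed in the automorphism group of $X$.
\cqfd

\emph{From now on, $\omega=\omega_\varphi$ is extremal.}
The lemma, applied to $\scal(\omega)$ and to the flow of $J\sK$, shows that adapted tori exist. Fix one, $T$.
After averaging, $\omega_X$ and $\varphi$ are $T$-invariant.
Choose the constant in $\ell_0$ so that $S(\varphi)=0$. Proposition \ref{prop_slope} then gives
\begin{equation}\label{eq_min}
M(u)\ge M(\varphi)\qquad\text{for all }u\in\cE^1 .
\end{equation}
As $M(u+c)-M(u)$ is linear in $c\in\R$, it follows that $M$ is invariant under addition of constants.

We write $\mu=\mu_\varphi$ and $v(u)=v_\varphi(u)$.
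Gradients and pointwise norms refer to $\omega$, and $\|\cdot\|_q$ is the norm of $L^q(\mu)$.

Let $g\in\Aut$ commute with $T$.
Write $g^*\omega_X=\omega_{a_g}$ with $E(a_g)=0$, and put $g^\sharp u=g^*u+a_g$.
This right action preserves $\cH$, $\cE^p$, $E$, $d_p$ and geodesics \cite{dr}.
It is continuous on $\cH$, hence on $\cE^p$ by density.
It also preserves $M$.
Indeed, $\ell_{g^\sharp u}=g^*\ell_u$, so \eqref{eq_link} shows that the differential of $M$ on $\cH$ is invariant.
Thus $M\circ g^\sharp=M+c$ on $\cH$ for a constant $c$, and then on $\cE^1$ by Proposition \ref{prop_conv} and semicontinuity.
Taking infima gives $c=0$.

Let $\fp$ be the space of $T$-invariant real functions with mean zero, bounded at all orders, whose gradient is holomorphic.
It is finite-dimensional and stable under Poisson brackets.
Let $G\subset\Aut$ be the connected Lie group with Lie algebra $J\nabla\fp\oplus\nabla\fp$. It commutes with $T$.
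If $T$ is maximal, Lemma \ref{lem_sym}(ii) gives $J\nabla\fp=\operatorname{Lie}(T)$, so that $G=T^\C$.

For $p\in\fp$, set
\[
\varphi^p_t:=\exp(t\nabla p)^\sharp\varphi=\varphi+\int_0^t\exp(r\nabla p)^*p\;dr .
\]
The two expressions agree because they have the same $dd^c$ and the same energy.
On $\XD$, this path solves $\ddot\varphi^p_t=|d\dot\varphi^p_t|^2$, with the norm of the metric at time $t$.
It is thus a subgeodesic with constant energy, hence a geodesic in the sense of (F3).

\begin{thm}\label{thm_min}
Let $u\in\cE^2$ satisfy $M(u)=M(\varphi)$ and $E(u)=E(\varphi)$. Then $u=\varphi^p_1$ for some $p\in\fp$.
\end{thm}

Together with \eqref{eq_min}, this is Theorem \ref{thm_main2}(i).

\subsection{Proof of Theorem \ref{thm_min}, and uniqueness}

Let $\cD f$ be the $J$-anti-invariant part of the Hessian of $f$, and $\lich=2\cD^*\cD$ the Lichnerowicz operator.
Since $\sK=\nabla\scal(\omega)$, the linearisation of $S$ at $\varphi$ is $-\lich$ (see \cite{gau}).
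So for $f\in\cC$,
\begin{equation}\label{eq_lin}
S(\varphi+\eps f)=-\eps\lich f+\mathcal O(\eps^2)\qquad\text{uniformly on }\XD .
\end{equation}
Put $N(f)=\sup(|f|/\rho+|dd^cf|)$.
Everything rests on the following estimate, proved in Section \ref{subsec_key}.

\begin{lem}\label{lem_key}
There is $C>0$ such that, for all $u\in\cE^1$ with $d_1(\varphi,u)\le1$ and all $f\in\cC$ with $N(f)\le\frac14$,
\[
-\int S(\varphi+f)\,v(u)\,\mu\le M(u)-M(\varphi)+C\,N(f)\sup|S(\varphi+f)| .
\]
\end{lem}

Apply this to $\pm\eps f$ and use \eqref{eq_lin}. For small $\eps>0$,
\[
\Big|\int v(u)\,\lich f\,\mu\Big|\le\eps^{-1}\big(M(u)-M(\varphi)\big)+C_f\,\eps .
\]
Consequently, if $d_1(\varphi,u_i)\le1$ and $M(u_i)\to M(\varphi)$, then
\begin{equation}\label{eq_weak}
\int v(u_i)\,\lich f\,\mu\longrightarrow0\qquad\text{for every }f\in\cC .
\end{equation}
We need two more lemmas. The first describes the $L^2$ kernel of $\lich$.

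\begin{lem}\label{lem_ker}
Let $v\in L^2(\mu)$ be $T$-invariant with mean zero.
If $\int v\,\lich f\,\mu=0$ for all compactly supported $f\in\cC$, then $v\in\fp$.
\end{lem}

\prf. ---
By averaging test functions over $T$, we get $\lich v=0$ as a distribution, so $v$ is smooth. Assume $\|v\|_2=1$.
Fix a cut-off function $\chi_0$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and let $\chi=\chi_0(\rho/R)$.
Then $|d\chi|+|\nabla d\chi|\le C/R$.
Put $a=\|\chi^2\cD v\|_2$ and $b=\|\chi\,dv\|_2$. The constants below do not depend on $R\ge1$.

As the Ricci curvature is bounded, Bochner's formula gives
$\|\Delta h\|_2^2\le2\|\cD h\|_2^2+C\|dh\|_2^2$ for compactly supported $h$.
With $h=\chi^2v$, this yields $\|\chi^2\Delta v\|_2\le C(a+b+1)$. Therefore
\[
b^2=\int\chi^2v\,\Delta v\,\mu-2\int\chi v\,\langle d\chi,dv\rangle\,\mu\le C(a+b+1),
\]
and so $b\le C(a+1)$.
Next, the identity $\int\langle\cD v,\cD(\chi^4v)\rangle\mu=0$ gives $a^2\le CR^{-1}a(b+1)$.
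Hence $a\le CR^{-1}(a+1)$.

As $R\to\infty$, we see that $a$ tends to $0$ and $b$ stays bounded.
So $\nabla v$ is holomorphic and $L^2$, and Lemma \ref{lem_sym}(i) applies.
\cqfd

The second lemma selects a convenient point in each $G$-orbit.

\begin{lem}\label{lem_gauge}
Let $u\in\cE^1$ with $E(u)=E(\varphi)$, and let $\eta>0$.
There is $g\in G$ such that $v=v(g^\sharp u)$ satisfies
\[
\|v\|_1\le\|v-p\|_1+\eta\|p\|_1\qquad\text{for all }p\in\fp .
\]
\end{lem}

\prf. ---
Give $G$ a left-invariant Riemannian metric for which $\nabla p$ has length at most $\|p\|_1$. It is complete.
The function $\Phi(g)=d_1(\varphi,g^\sharp u)$ is continuous and nonnegative.
Ekeland's principle \cite{eke} provides $g$ with $\Phi(g')\ge\Phi(g)-\eta\operatorname{dist}(g,g')$ for all $g'$.
Take $g'=g\exp(-t\nabla p)$, and rename $g^\sharp u$ as $u$. We obtain
\begin{equation}\label{eq_ek}
d_1(\varphi^p_t,u)\ge\|v\|_1-\eta t\|p\|_1 .
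\end{equation}
Let $(u_t)$ be the geodesic from $\varphi$ to $u$, and $h_t=\max(u_t,\varphi^p_t)$.
Since $E(u_t)=E(\varphi^p_t)$, the triangle inequality through $h_t$, (F1) and (F2) give
\[
d_1(\varphi^p_t,u_t)\le2\big(E(h_t)-E(\varphi^p_t)\big)\le2\int(u_t-\varphi^p_t)_+\,\mu_{\varphi^p_t}.
\]
Now $\mu_{\varphi^p_t}=(1+\mathcal O(t))\mu$, and $(u_t-\varphi^p_t)/t$ tends in $L^1(\mu)$ to $v-p$, which has mean zero.
The right-hand side is thus $t\|v-p\|_1+o(t)$. Hence
\[
d_1(\varphi^p_t,u)\le t\|v-p\|_1+(1-t)\|v\|_1+o(t).
\]
Compare with \eqref{eq_ek} and let $t\to0$.
\cqfd

\prf\ \textit{of Theorem \ref{thm_min}. ---}
Apply Lemma \ref{lem_gauge} with $\eta=\frac12$, and let $v=v(g^\sharp u)$.
By Lemma \ref{lem_vel}, $v$ is in $L^2(\mu)$ and has mean zero.
By invariance and convexity, $M$ equals $M(\varphi)$ along the geodesic from $\varphi$ to $g^\sharp u$.
Apply \eqref{eq_weak} to a constant sequence, equal to the point of this geodesic at a small positive time.
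This gives $\int v\,\lich f\,\mu=0$ for all $f\in\cC$, so $v\in\fp$ by Lemma \ref{lem_ker}.
Taking $p=v$ in Lemma \ref{lem_gauge} gives $v=0$. By \eqref{eq_vel}, $g^\sharp u=\varphi$.

It remains to describe the orbit of $\varphi$.
The stabiliser $H$ of $\omega$ in $G$ is closed, with Lie algebra $J\nabla\fp$.
It preserves $\fp$ and its $L^2$ norm, and $[\nabla\fp,\nabla\fp]\subset J\nabla\fp$.
So $G/H$ is a naturally reductive Riemannian homogeneous space.
Its geodesics through the origin are the curves $\exp(t\nabla p)H$.
The Hopf--Rinow theorem gives $G=\exp(\nabla\fp)H=H\exp(\nabla\fp)$, whence $u=\varphi^p_1$ for some $p$.
\cqfd

\prf\ \textit{of Theorem \ref{thm_main2}(ii). ---}
Let $T'\supset T$ be a maximal compact torus of $\Aut$.
The minimisers of $M$ in $\cE^2$ with energy $E(\varphi)$ form a closed convex subset of a complete CAT(0) space.
The torus $T'$ acts on this subset by isometries, with bounded orbits, so it has a fixed point \cite[II.2.8]{bh}.
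By Theorem \ref{thm_min}, $g^*\omega$ is $T'$-invariant for some $g\in G$.
Thus $gT'g^{-1}\supset T$ is a maximal torus adapted to $\omega$.

Let now $\omega_1,\omega_2$ be two extremal metrics.
Maximal compact tori of a connected Lie group are conjugate.
After pulling back, we may thus assume that one torus $T$ is adapted to both metrics.
Let $\sK_i$, $\ell^i$ and $M_i$ be the corresponding data, and $\ell=\ell^1-\ell^2$.
Then $E_\ell=M_1-M_2$ on $\cH$ is invariant under addition of constants, and under the flow of $\sK_1-\sK_2$.
Differentiating at $0$ gives first $\int\ell_0\,\mu_0=0$, then $\int\ell_0^2\,\mu_0=0$.
So $M_1=M_2$. The potential of $\omega_2$ is then a minimiser of $M_1$ in $\cE^2$, and Theorem \ref{thm_min} concludes.
\cqfd

\subsection{Main technical argument: proof of Lemma \ref{lem_key}}\label{subsec_key}

Assume $f\ne0$, and put $\psi=\varphi+f\in\cP$ and $\eps=2N(f)\le\frac12$. Constants depend only on $\varphi$.
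The point is that initial velocities depend in a Lipschitz way on the starting potential:
\begin{equation}\label{eq_lip}
\|v_\psi(u)-v(u)\|_1\le C\eps .
\end{equation}

\head{A subgeodesic issued from $\psi$}
Let $\zeta=\varphi+f/\eps$.
Then $\frac12\omega\le\omega_\zeta\le\frac32\omega$ and $|\zeta-\varphi|\le\rho$.
So $\zeta$ lies in $\cP$, and in a fixed bounded subset of $\cE^1$.
We have $\psi=(1-\eps)\varphi+\eps\zeta$. Put likewise
\[
u'=(1-\eps)u+\eps\zeta .
\]
If $(u_t)$ is the geodesic from $\varphi$ to $u$, then $(1-\eps)u_t+\eps\zeta$ is a subgeodesic from $\psi$ to $u'$.
It lies below the geodesic with the same ends, so
\begin{equation}\label{eq_onesided}
v_\psi(u')\ge(1-\eps)\,v(u).
\end{equation}

\head{Comparison of integrals}
By concavity of $E$, the potential $u'$ also stays in a bounded subset of $\cE^1$. So (F1) and (F2) give
\[
d_1(u,u')\le C\eps\int|u-\zeta|\,(\mu_u+\mu_{u'})\le C\eps,
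\]
and in the same way $d_1(\varphi,\psi)\le C\eps$.
Moreover $|\mu_\psi-\mu|\le C\eps\mu$, $\mu\le C\mu_\psi$ and $\|v(u)\|_1\le1$. By \eqref{eq_vel},
\[
\int\big(v_\psi(u')-(1-\eps)v(u)\big)\mu_\psi
=\big(E(u')-E(\psi)\big)-\big(E(u)-E(\varphi)\big)+\mathcal O(\eps)=\mathcal O(\eps).
\]
The integrand is nonnegative by \eqref{eq_onesided}, so $\|v_\psi(u')-v(u)\|_1\le C\eps$.
By \eqref{eq_contr}, we also have $\|v_\psi(u')-v_\psi(u)\|_1\le C\eps$. This proves \eqref{eq_lip}.

\head{Conclusion}
Proposition \ref{prop_slope} at $\psi$, and \eqref{eq_min}, give
\[
-\int S(\psi)\,v_\psi(u)\,\mu_\psi\le M(u)-M(\psi)\le M(u)-M(\varphi).
\]
By \eqref{eq_lip}, replacing $v_\psi(u)\mu_\psi$ with $v(u)\mu$ changes the integral by at most $C\eps\sup|S(\psi)|$.
\cqfd

\section{Application to the stability of the pair}\label{sctn_app}

\subsection{Coercivity of the K-energy (smooth divisor)}

We keep the notation of Section \ref{subsec_stat}. For $T$ maximal, the next result is Theorem \ref{thm_main2}(iii).

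\begin{thm}[$D$ smooth]\label{thm_coer}
There are $\delta,C>0$ such that, for all $u\in\cE^1$ with $E(u)=E(\varphi)$,
\[
M(u)-M(\varphi)\ge\delta\inf_{g\in G}d_1(\varphi,g^\sharp u)-C .
\]
\end{thm}

In the compact case one uses the $d_1$-compactness of sets of bounded entropy \cite{dr,bdl2}.
Here energy may escape along the cusps, and we prove compactness of the velocities instead.
We need two families of test functions. The first will exclude oscillation and concentration in the interior.
Fix $q>2m$, so that $W^{4,q}\subset C^{3,\alpha}$ for some $\alpha>0$.

\begin{lem}\label{lem_presc}
Let $\Omega\Subset\XD$ be open and $T$-invariant.
There are $\eps_0,C>0$ and a compact set $\Omega'\subset\XD$ with the following property.
For every $y\in\cC$ supported in $\Omega$ with $|y|\le1$, and every $\eps\in(0,\eps_0]$,
there are $f,h\in\cC$ supported in $\Omega'$ such that
\[
S(\varphi+f)=\eps(y+h),\qquad\|f\|_{W^{4,q}}\le C\eps,\qquad\|h\|_{C^1}\le C .
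\]
\end{lem}

\prf. ---
Take an invariant cut-off function $\chi$ equal to $1$ near $\overline\Omega$, with compact support $\Omega'\subset\XD$.
By \eqref{eq_reg}, there is a smooth invariant K\"ahler metric $\omega'$ on $X$ equal to $\omega$ near $\Omega'$.
The map
\[
f'\longmapsto\scal(\omega'+dd^cf')-\scal(\omega')-Af'
\]
is smooth from a neighbourhood of $0$ in $W^{4,q}(X)$ to $L^q(X)$.
Its differential at $0$ is $-\Delta^2-A$ plus fixed terms of lower order, so it is invertible for a large constant $A$.
By the inverse function theorem, the map takes the value $\eps y$ at some $f'$ with $\|f'\|_{W^{4,q}}\le C\eps$.
This $f'$ is invariant by local uniqueness, and smooth by elliptic regularity.

The equation is quasilinear.
Off $\overline\Omega$, it can be read as a homogeneous linear elliptic equation for $f'$,
whose coefficients are smooth functions of the $3$-jet of $f'$.
Two applications of the Schauder estimates give $\|f'\|_{C^5}\le C\eps$ on any fixed compact subset of $X\backslash\overline\Omega$.

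Set $f=\chi f'$ and $h=\eps^{-1}S(\varphi+f)-y$.
Near $\overline\Omega$ we have $\eps h=Af'-\sK\cdot f'$.
Away from $\overline\Omega$, we have $y=0$ and $f=\mathcal O(\eps)$ in $C^5$.
In both regions $h$ is bounded in $C^1$.
\cqfd

The second family controls the cusps. It is built from \cite[Thm.~3]{auv3}, which says the following.
If $D$ is smooth and $D_j=\{z^1=0\}$ locally, then at all orders
\[
\omega=a_j\frac{i\,dz^1\wedge d\overline{z^1}}{|z^1|^2\log^2(|z^1|^2)}+\omega_j+\mathcal O\big(\big|\log|z^1|\big|^{-\gamma}\big),
\]
where $a_j,\gamma>0$ and $\omega_j$ is pulled back from a K\"ahler metric on $D_j$.

\begin{lem}[$D$ smooth]\label{lem_bar}
For $0<\eta\le1$, let $\beta_\eta$ be a primitive of $b_\eta(x)=e^{x/2}/(1+\eta e^{x/2})$.
Then $\beta_\eta(\rho)\in\cC$, and there are $c,C,R_0>0$, independent of $\eta$, such that
\[
|\lich(\beta_\eta(\rho))|\le C\,b_\eta(\rho)\ \text{ on }\XD,\qquad
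\lich(\beta_\eta(\rho))\ge c\,b_\eta(\rho)\ \text{ on }\{\rho\ge R_0\}.
\]
\end{lem}

\prf. ---
For any function $\beta$, we have $\lich(\beta(\rho))=\sum_{k=1}^4A_k\,\beta^{(k)}(\rho)$,
with bounded coefficients $A_k$ that do not depend on $\beta$.
Near $D_j$, the function $\rho$ equals $x=\log(-\log|z^1|^2)$,
up to a constant and to an error tending to $0$ at all orders.
The limits of the $A_k$ can therefore be computed on the cusp factor of the product model.

On a cusp of curvature $-1$, one has $\lich=\Delta^2+2\Delta$, and $\Delta=-\partial_x^2+\partial_x$ on functions of $x$.
Hence $(A_1,A_2,A_3,A_4)$ tends along $D_j$ to a positive multiple of $(2,-1,-2,1)$.

Write $b=b_\eta$ and $e=\eta b\in(0,1)$. Then
\[
b'=\tfrac12b(1-e),\qquad b''=\tfrac14b(1-e)(1-2e),\qquad b'''=\tfrac18b(1-e)(1-6e+6e^2).
\]
So $|b^{(k)}|\le2^{-k}b$ for $k\le3$, and $2b-b'-2b''+b'''\ge\frac78b$. Both estimates follow.
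Finally, $b_\eta$ and all its derivatives are bounded for fixed $\eta$, so $\beta_\eta(\rho)\in\cC$.
\cqfd

\prf\ \textit{of Theorem \ref{thm_coer}. ---}
Suppose that the statement fails. Then there are $w_i\in\cE^1$ with $E(w_i)=E(\varphi)$ and
\[
0\le M(w_i)-M(\varphi)\le\frac1i\inf_{g\in G}d_1(\varphi,g^\sharp w_i)-1 .
\]
Replace $w_i$ with the point of its orbit given by Lemma \ref{lem_gauge} for $\eta=1/i$.
Let $u_i$ be the point at $d_1$-distance $1$ from $\varphi$ on the geodesic to $w_i$, and $v_i=v(u_i)$.
By convexity, $M(u_i)\to M(\varphi)$, so \eqref{eq_weak} holds. We also have
\[
\|v_i\|_1=1,\qquad\int v_i\,\mu=0,\qquad v_i\le u_i-\varphi\le C\rho .
\]
By homogeneity of the inequality in Lemma \ref{lem_gauge},
\begin{equation}\label{eq_far}
1\le\|v_i-p\|_1+\tfrac1i\|p\|_1\qquad\text{for all }p\in\fp .
\end{equation}
We contradict this by showing that a subsequence of $(v_i)$ converges in $L^1(\mu)$ to an element of $\fp$.

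\head{The weak limit}
After extraction, $v_i\mu$ converges weakly to a $T$-invariant Radon measure on $\XD$.
By \eqref{eq_weak} and ellipticity, this measure is $v\mu$ with $v$ smooth and $\lich v=0$.
Moreover $\|v\|_1\le1$ and $v\le C\rho$.
For $f\in\cC$, the functions $\lich(\chi_0(\rho/R)f)$ are bounded uniformly in $R$.
By dominated convergence,
\begin{equation}\label{eq_vker}
\int v\,\lich f\,\mu=0\qquad\text{for all }f\in\cC .
\end{equation}

\head{Local strong convergence}
Fix $\Omega$ and $\eps$ as in Lemma \ref{lem_presc}.
Choose $y_i\in\cC$ supported in $\Omega$, with $|y_i|\le1$ and
\[
-\int y_i(v_i-v)\,\mu\ge\int_\Omega|v_i-v|\,\mu-\frac1i .
\]
Let $f_i,h_i$ be given by that lemma. As $N(f_i)\le C\eps$, Lemma \ref{lem_key} gives, for small $\eps$,
\[
-\int(y_i+h_i)\,v_i\,\mu\le\eps^{-1}\big(M(u_i)-M(\varphi)\big)+C\eps .
\]
On the other hand, $\eps(y_i+h_i)=-\lich f_i+\mathcal O(\eps^2)$ in $L^q(\Omega')$.
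So \eqref{eq_vker} gives $\big|\int(y_i+h_i)v\,\mu\big|\le C\eps$.
The $h_i$ are supported in $\Omega'$ and relatively compact in $C^0$, hence $\int h_i(v_i-v)\mu\to0$.
Altogether,
\[
\limsup_{i\to\infty}\int_\Omega|v_i-v|\,\mu\le C\eps .
\]
As $\eps$ is arbitrary, $v_i\to v$ in $L^1_{\rm loc}(\XD)$.

\head{No loss at the cusps}
The functions $(v_i-v)_+$ are dominated by $C\rho+|v|\in L^1(\mu)$, so they tend to $0$ in $L^1(\mu)$.
By Lemma \ref{lem_bar}, the function $B=\lich(\beta_1(\rho))$ is bounded, and at least $c/2$ on $\{\rho\ge R_0\}$.
Using the local convergence, we get
\[
\frac c2\int_{\{\rho\ge R_0\}}(v_i-v)_-\,\mu\le-\int(v_i-v)\,B\,\mu+o(1).
\]
The right-hand side tends to $0$ by \eqref{eq_weak} and \eqref{eq_vker}.
Hence $v_i\to v$ in $L^1(\mu)$, and $v$ has mean zero.

\head{Square integrability of the limit}
Apply \eqref{eq_vker} to $\beta_\eta(\rho)$. By Lemma \ref{lem_bar} and the bound $v\le C\rho$,
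\[
c\int_{\{\rho\ge R_0\}}v_-\,b_\eta(\rho)\,\mu\le C+C\int\rho\,e^{\rho/2}\mu .
\]
The right-hand side is finite, because $\mu(\{\rho\ge R\})=\mathcal O(e^{-R})$.
Letting $\eta\to0$ gives $\int|v|e^{\rho/2}\mu<\infty$.

Unwrapping the small circles of the cusp provides the usual quasi-coordinates around any point $x$.
These are local biholomorphisms from a fixed ball, in which $\omega$ is uniformly equivalent to the flat metric and uniformly bounded at all orders.
They are at most $Ce^{\rho(x)}$-to-one, and $|\rho-\rho(x)|\le C$ on their image.
The interior estimate for $\lich v=0$ in these charts gives
\[
|v(x)|\le Ce^{\rho(x)}\int_{\{|\rho-\rho(x)|\le C\}}|v|\,\mu\le Ce^{\rho(x)/2}.
\]
Thus $\int v^2\mu\le C\int|v|e^{\rho/2}\mu<\infty$, and $v\in\fp$ by Lemma \ref{lem_ker}.
Taking $p=v$ in \eqref{eq_far} gives the contradiction.
\cqfd

\subsection{A numerical constraint for every test configuration}\label{subsec_tc}

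The divisor may again have crossings. We begin with a statement that needs no polarisation.

\begin{prop}\label{prop_ray}
Every geodesic ray $(r_t)_{t\ge0}$ in $\cE^2$ satisfies $\liminf_{t\to\infty}M(r_t)/t\ge0$.
If equality holds, there are $p\in\fp$ and $c\in\R$ such that $d_2(r_t,\varphi^p_t+ct)$ is bounded.
\end{prop}

\prf. ---
The inequality follows from \eqref{eq_min}. Suppose that $M(r_{t_n})/t_n\to0$ with $t_n\to\infty$.
Parametrise the geodesic from $\varphi$ to $r_{t_n}$ by $[0,t_n]$.
As $\cE^2$ is complete and CAT(0), these segments converge to a ray $(r'_t)$ issued from $\varphi$,
with $d_2(r_t,r'_t)$ bounded \cite[II.8.2]{bh}.
By convexity and semicontinuity, $M(r'_t)\le M(\varphi)$.

Write $E(r'_t)=E(\varphi)+ct$.
By Theorem \ref{thm_min}, $r'_t-ct=\varphi_1^{p(t)}$ for some $p(t)\in\fp$.
Uniqueness of geodesics gives $r'_{st}-cst=\varphi_s^{p(t)}$ for $0\le s\le1$.
Comparing initial velocities, we find $p(t)=t\,p(1)$.
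\cqfd

\head{Reminder: test configurations}
Let $[\omega_X]=4\pi c_1(L)$ with $L$ ample.
Let $(\sX,\sL)$ be a normal ample $T$-equivariant test configuration, compactified over $\mathbb P^1$,
and let $\mathscr D$ be the closure of $D\times\C^*$ in $\sX$.
We call it a \emph{product configuration of the pair} if it is induced by a $\C^*$-action on $X$
that preserves $D$ and commutes with $T$.

The mean scalar curvature of the Poincar\'e class is $\sbar^D=-m\,(K_X+D)\cdot L^{m-1}/L^m$.
The Donaldson--Futaki invariant with cone angle zero is
\[
\DF^D(\sX,\sL)=\frac1{L^m}\Big((K_{\sX/\mathbb P^1}+\mathscr D)\cdot\sL^m+\frac{\sbar^D}{m+1}\,\sL^{m+1}\Big).
\]
The configuration defines a geodesic ray $(r_t)$ of bounded potentials issued from any given $r_0\in\cH$ \cite{ps,ber}.
Here $t=-\log|\tau|^2$, with $\tau$ the coordinate on the base.
Changing $r_0$ changes the ray by a uniformly bounded amount.

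Let $\langle\sK,\sX\rangle$ be the slope of the affine function $t\mapsto E_\ell(r_t)-\sbar^DE(r_t)$.
Up to normalisation, it is the Futaki--Mabuchi product of $\sK$ with the $\C^*$-action on the central fibre \cite{bwn,his2}.
The relative invariant of \cite{sze} is, up to a positive factor,
\[
\DF^D_\sK(\sX,\sL)=\DF^D(\sX,\sL)+\langle\sK,\sX\rangle .
\]
Finally let $J(u)=\int u\,\mu_0-E(u)$, and let $J^{\rm NA}(\sX,\sL)$ be its slope at infinity along the ray.
The reduced norm $J^{\rm NA}_T$ is the infimum of $J^{\rm NA}$ over the twists of $(\sX,\sL)$ by $\operatorname{Lie}(T)$.
We use three known results, which do not involve cusps.

\begin{enumerate}[(T1)]
\item \cite{bhj,li} Along the ray, $E$ has slope $\sL^{m+1}/((m+1)L^m)$,
and the last term of \eqref{eq_link} has slope at infinity $\mathscr D\cdot\sL^m/L^m$.
The slope at infinity of $\mathcal K-\sbar_XE$ is
\[
(K_{\sX/\mathbb P^1}+\sX_{0,\rm red}-\sX_0)\cdot\sL^m/L^m .
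\]
\item \cite{ber,bdl2} Suppose that $r_t=\exp(t\sZ)^\sharp r_0+ct$, where $J\sZ$ is a Hamiltonian Killing field of $\omega_{r_0}$.
Then $(\sX,\sL)$ is the product configuration generated by $\sZ$.
\item \cite{his1} The slope at infinity of $\inf_{g\in T^\C}J(g^\sharp r_t)$ is $J^{\rm NA}_T(\sX,\sL)$.
\end{enumerate}

\prf\ \textit{of Theorem \ref{thm_main1}. ---}
By \eqref{eq_link} and (T1),
\begin{equation}\label{eq_DF}
\DF^D_\sK(\sX,\sL)=\lim_{t\to\infty}\frac{M(r_t)}t+\frac{(\sX_0-\sX_{0,\rm red})\cdot\sL^m}{L^m}.
\end{equation}
Both terms are nonnegative, which proves the inequality.
Both vanish for a product configuration of the pair:
the central fibre is then reduced, and $M$ is invariant under the $\C^*$-action.

Conversely, assume $\DF^D_\sK(\sX,\sL)=0$.
By Proposition \ref{prop_ray}, the ray stays at bounded $d_2$-distance from $\exp(t\sZ)^\sharp\varphi+ct$,
where $\sZ=\nabla p$ and $p\in\fp$.
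By Lemma \ref{lem_sym}(ii), $T$ and the flow of $J\sZ$ lie in a compact torus.
Choose $r_0$ so that $\omega_{r_0}$ is invariant under this torus.
Then $\exp(t\sZ)^\sharp r_0+ct$ is a geodesic ray with the same origin as $(r_t)$, and at bounded distance from it.
In a CAT(0) space, two such rays coincide.
By (T2), $(\sX,\sL)$ is the product configuration generated by $\sZ$.
This field is tangent to $D$ and commutes with $T$, as required.

\head{The uniform inequality}
Assume that $D$ is smooth and $T$ is maximal, so that $G=T^\C$.
By (F1), $J(u)\le C\,d_1(\varphi,u)+C$ whenever $E(u)=E(\varphi)$.
Both $M$ and $J$ are invariant under addition of constants.
Theorem \ref{thm_coer} therefore gives $\delta,C>0$, independent of the configuration, such that
\[
M(r_t)\ge\delta\inf_{g\in T^\C}J(g^\sharp r_t)-C .
\]
Divide by $t$, let $t\to\infty$, and use \eqref{eq_DF} and (T3).
\cqfd

\end{document}
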